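\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\swapnumbers

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Gen}{\mathcal G}
\newcommand{\oa}{{\mathcal O}_A}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\dr}{\operatorname{dr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Nuclear dimension of $C^*(E)$ and $\oa$]
{The nuclear dimension of graph algebras and of\\ Cuntz-Krieger algebras for infinite matrices}
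\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every graph $C^*$-algebra, and the Cuntz-Krieger algebra of every finite or infinite $0$-$1$ matrix, has nuclear dimension at most one. This answers a question of Evington, Ng, Sims and White.
\end{abstract}

\maketitle

\section*{Introduction}

Let $C^*(E)$ be the $C^*$-algebra of a directed graph $E$. When Winter and Zacharias introduced nuclear dimension in \cite{wz}, they showed that it equals one for the Cuntz algebras $\mathcal O_n$ with $n$ finite, and that
\begin{equation}\label{estimate}
\max\{\dn J,\ \dn \A/J\}\ \le\ \dn\A\ \le\ \dn J+\dn\A/J+1
\end{equation}
for every ideal $J$ of a $C^*$-algebra $\A$.

The bound $\dn C^*(E)\le1$ has since been proved for simple and for purely infinite graph algebras and some of their extensions \cite{rst,rss,bgsw,ev}, for the Toeplitz and Cuntz-Toeplitz algebras \cite{bw,easo}, for stably finite graph algebras \cite{hw}, and for certain extensions of commutative algebras by Kirchberg algebras \cite{ensw}. Under Condition (K), Faurot and Schafhauser obtained the bound two \cite{fs}. Evington, Ng, Sims and White ask in \cite[Question C]{ensw} whether the bound one holds for every graph, and this is recorded as a conjecture in \cite{chan}. The difficulty is that circle algebras and purely infinite algebras may alternate any number of times in a composition series of $C^*(E)$, and \eqref{estimate} loses something at every step. We are not aware of any earlier finite bound valid for all graphs.

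In Theorem \ref{main} we answer the question affirmatively. The theorem also covers ultragraph algebras and the algebras $\oa$ of Exel and Laca \cite{el1}. Parts of the proof resemble the way in which Exel and Laca computed $K_*(\oa)$ in \cite{el2}. They take the generators finitely many at a time, record the failure of the Cuntz-Krieger sum in the commutative ring generated by the rows of $A$ and of the identity matrix, and show by a telescoping sum that a projection carried along a path contributes nothing beyond the projection it started from. For us, the atoms of the finite pieces of that ring are the vertices of finite graphs, as in \cite{rs}. The paths leading to a sink, or into any hereditary set of vertices, span algebras of compact operators. A telescoping product of rotations, Lemma \ref{telescope}, then shows that the long paths contribute nothing to the nuclear dimension.

Along the way we find that the lower estimate in \eqref{estimate} is exact for extensions induced from extensions by the compact operators, Theorem \ref{induced}. For the compact operators themselves this was known for commutative quotients \cite{bw,gt} and for $\mathcal O_\infty$-stable ones \cite{easo,ev}. In Section \ref{further} we prove the same for all ideals of real rank zero, and we compute the nuclear dimension of every separable type I algebra.

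Two ideas are borrowed. Making the ideal and the quotient share a summand of the approximation, and using Lin's theorem for that purpose, is due to Brake and Winter \cite{bw}. Conjugating each summand separately to a model goes back to Matui and Sato \cite{ms}.

\section{Preliminaries.}\label{prelim}

We abbreviate ``completely positive and contractive'' to c.p.c. An {\em order zero map} is a c.p.c.\ map that preserves orthogonality of positive elements. By \cite{wz0}, an order zero map $\varphi:\A\to\B$ with unital domain has the form $\varphi=\varphi(1)\pi_\varphi$, where $\pi_\varphi:\A\to\B^{**}$ is a homomorphism whose range commutes with $\varphi(1)$. If $f\in C_0(0,1]$ and $0\le f\le1$, then $f(\varphi):=f(\varphi(1))\pi_\varphi$ is an order zero map into $C^*(\varphi(\A))$. For $0<\delta<1$ we will use the functions
$$
(t-\delta)_+\qquad\text{and}\qquad f_\delta(t):=\min\{1,t/\delta\}.
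$$
Order zero maps with finite-dimensional domain lift through quotient maps, because cones over finite-dimensional algebras are projective \cite{lor}.

By definition, $\dn\A\le n$ if the identity map of $\A$ is a point-norm limit of maps $\sum_{i=0}^n\varphi_i\psi_i$, where $\psi_i:\A\to F_i$ is c.p.c., $F_i$ is finite-dimensional, and $\varphi_i:F_i\to\A$ has order zero. If one can also arrange that $\|\sum_i\varphi_i(1)\|\le1$, then the {\em decomposition rank} $\dr\A$ is at most $n$ \cite{kw}. Neither number changes when a unit is adjoined. Nuclear dimension does not increase on passing to ideals, quotients, or closures of directed unions, and it is the same for an algebra and a full corner. A separable algebra has nuclear dimension zero if and only if it is AF. For these facts see \cite[\S2]{wz} and \cite[\S3]{kw}.

Fix a free ultrafilter $\omega$ on $\mathbb N$, and view $\A$ inside its norm ultrapower $\A_\omega$. We denote a bounded sequence and its class by the same symbol $(a_m)$. If $J$ is an ideal of $\A$, we write $\dot a$ for the image of $a$ in $\A/J$. The kernel of $\A_\omega\to(\A/J)_\omega$ is $J_\omega$. Two standard facts will be used repeatedly.

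\begin{enumerate}
\item[(A)] For every separable $C^*$-subalgebra $\D\subset\A_\omega$ there is a positive contraction $e\in J_\omega\cap\D'$ such that $ex=x$ for all $x\in\D\cap J_\omega$. One chooses the terms of $e$ from a quasicentral approximate unit of $J$.

\smallskip
\item[(B)] Let $\iota:\D\to\mathcal M$ be a unital inclusion of $C^*$-algebras. If $\theta:\D\to\mathcal M$ and $\iota-\theta$ are completely positive, then $\theta(x)=\theta(1)x=x\theta(1)$ for all $x\in\D$. This is Arveson's Radon-Nikodym theorem \cite[Theorem 1.4.2]{arv}, since a representation is its own minimal dilation.
\end{enumerate}

A {\em Cuntz-Krieger family} for a graph $E=(E^0,E^1,r,s)$ consists of orthogonal projections $p_v$ and partial isometries $s_e$ with orthogonal ranges, such that $s_e^*s_e=p_{r(e)}$, $s_es_e^*\le p_{s(e)}$, and $p_v=\sum_{s(e)=v}s_es_e^*$ whenever this sum is finite and nonempty. The algebra $C^*(E)$ is universal for such families. It is the closed span of the elements $s_\mu s_\nu^*$, where $\mu$ and $\nu$ are paths with a common range.

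Let $A$ be a $0$-$1$ matrix over a set $\Gen$, with no zero rows. The algebra $\oa$ of \cite{el1} is generated by partial isometries $S_i$, $i\in\Gen$, with orthogonal ranges and commuting initial projections, which satisfy $(S_i^*S_i)S_j=A(i,j)S_j$. There is one more defining relation, which we will not need.

\section{Factorable maps.}\label{factorable}

In this section $\A$ is separable and unital. It will be convenient to handle the summands of an approximation one at a time.

\begin{definition}
A map $\theta:\A\to\A_\omega$ is {\em factorable} if $\theta(a)=(\varphi_m\psi_m(a))$ for some finite-dimensional algebras $F_m$, c.p.c.\ maps $\psi_m:\A\to F_m$ and order zero maps $\varphi_m:F_m\to\A$. A positive contraction $h\in\A_\omega\cap\A'$ is {\em factorable} if the map $a\mapsto ha$ is.
\end{definition}

If the inclusion $\A\to\A_\omega$ is a point-norm limit of sums of $n+1$ factorable maps, then $\dn\A\le n$, as one sees by selecting a suitable index $m$. Since unitaries of $\A_\omega$ lift to sequences of unitaries, a unitary conjugate of a factorable map is factorable.

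\begin{lemma}\label{sum}
If $\theta$ and $\theta'$ are factorable and $\theta(1)\theta'(1)=0$, then $\theta+\theta'$ is a norm limit of factorable maps.
\end{lemma}

\begin{proof}
Fix $0<\delta<1$, and let $q_m$ be the spectral projection of $\psi_m(1)$ for $[\delta,1]$. Since $\psi_m(a)\psi_m(a)^*\le\|a\|^2\psi_m(1)$, compressing $\psi_m$ by $q_m$ changes it by at most $2\sqrt\delta$. Replace $F_m$ by $q_mF_mq_m$ and put $u_m=\varphi_m(q_m)$, so that $(u_m)\le\delta^{-1}\theta(1)$. Then replace the restricted map $\varphi_m$ by $(\varphi_m-\delta)_+$. This changes it by at most $\delta$, and its value at the unit becomes $a_m=(u_m-\delta)_+$. Do the same for $\theta'$. We have $(u_m)(u_m')=0$, so
$$
\eta_m:=\|f_\delta(u_m)f_\delta(u_m')\|\to0\quad\text{along }\omega,
$$
and we may disregard the indices with $\eta_m\ge1$.

Let $x_m=(1-f_\delta(u_m))a_m'$. From $f_\delta(u_m)a_m=a_m$ and $f_\delta(u'_m)a'_m=a'_m$ we get
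$$
a_mx_m=0,\qquad\|x_m-a_m'\|\le\eta_m,\qquad(1-\eta_m)^2(a_m')^2\le x_m^*x_m\le(a_m')^2 .
$$
Let $x_m=v_m|x_m|$ be the polar decomposition in $\A^{**}$. Conjugation by $v_m$ is an isomorphism from the hereditary subalgebra of $\A$ generated by $a_m'$ onto the one generated by $x_mx_m^*$. The former contains the range of $\varphi_m'$, and the latter is orthogonal to $a_m$. Hence $\varphi_m\oplus v_m\varphi_m'(\cdot)v_m^*$ is an order zero map from $F_m\oplus F_m'$ to $\A$. Finally,
$$
\|v_m\varphi_m'(\cdot)v_m^*-\varphi_m'\|\le2\|(v_m-1)a_m'\|\le2\big\|a_m'-|x_m|\big\|+2\eta_m\to0 .
$$
So $\theta+\theta'$ is within $4\sqrt\delta+2\delta$ of a factorable map.
\end{proof}

\begin{lemma}\label{ideal}
Let $J$ be an ideal of $\A$ with $\dn J\le n$, let $\D$ be a separable $C^*$-algebra with $\A\subset\D\subset\A_\omega$, and let $u\in J_\omega\cap\D'$ be a positive contraction. Then $u=d_0+\dots+d_n$, where the $d_i\in\A_\omega\cap\D'$ are positive and $ed_i$ is factorable for every positive contraction $e\in\D\cap\A'$.
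\end{lemma}

\begin{proof}
Write $u=(u_m)$ with positive contractions $u_m\in J$, and let $x^l=(x^l_m)$, $l\in\mathbb N$, be dense in $\D$. For each $m$ choose an approximation $\sum_{i=0}^n\varphi_{i,m}\psi_{i,m}$ of the identity of $J$, through algebras $F_{i,m}$, with error less than $1/m$ on $u_m^{1/2}x_m^lu_m^{1/2}$ for $l\le m$. Let $G_i$ be the ultraproduct of the $F_{i,m}$. Let $\Phi_i:G_i\to\A_\omega$ be the order zero map induced by the $\varphi_{i,m}$, and define $\Psi_i:\D\to G_i$ by
$$
\Psi_i((x_m))=\big(\psi_{i,m}(u_m^{1/2}x_mu_m^{1/2})\big).
$$
Then $\sum_i\Phi_i\Psi_i(x)=ux$, and $x\mapsto(1-u)x$ is completely positive. By (B),
\begin{equation}\label{PhiPsi}
\Phi_i\Psi_i(x)=d_ix=xd_i\qquad(x\in\D),
\end{equation}
where $d_i=\Phi_i\Psi_i(1)$. If $e=(e_m)$ with positive contractions $e_m$, then the maps $a\mapsto\psi_{i,m}(u_m^{1/2}e_m^{1/2}ae_m^{1/2}u_m^{1/2})$ and $\varphi_{i,m}$ factor $a\mapsto ed_ia$.
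\end{proof}

In particular, taking $J=\D=\A$, we see that if $\dn\A\le n$ then $1$ is a sum of $n+1$ factorable elements.

\section{Telescoping, and extensions induced from the compact operators.}\label{extensions}

The next lemma allows us to change a positive element by conjugation, provided that it takes each of the values $1/N,2/N,\dots,1$ on a copy of the place where the change is made. The path of rotations in the proof is a familiar device from the theory of inductive limits of real rank zero.

\begin{lemma}\label{telescope}
Let $h$ and $h'$ be positive contractions in a unital $C^*$-algebra $\mathcal M$, and let $L$ be the ideal of $C^*(1,h,h')$ generated by $h-h'$. Suppose $y_1,\dots,y_N\in\mathcal M$ satisfy
$$
xy_j=0,\qquad y_j^*y_lx=\delta_{j,l}\,x,\qquad hy_jx=\tfrac jN\,y_jx\qquad(x\in L).
$$
Then there is a unitary $w\in\mathcal M$ with $\|whw^*-h'\|\le2/N$.
\end{lemma}

\begin{proof}
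Put $t_j=j/N$ and $\Delta=\diag(t_0,\dots,t_N)$. Let $R_j(\alpha)\in M_{N+1}$ be the rotation through $\alpha$ in the plane of the coordinates $0$ and $j$. Define a continuous path of unitaries by $V(0)=1$ and
$$
V(t)=R_j\big(\tfrac{\pi N}2(t-t_{j-1})\big)V(t_{j-1})\qquad(t_{j-1}\le t\le t_j).
$$
By induction, $V(t_j)\Delta V(t_j)^*=\diag(t_j,t_0,\dots,t_{j-1},t_{j+1},\dots,t_N)$. For $t_{j-1}\le t\le t_j$, the block of $V(t)\Delta V(t)^*$ in the coordinates $0$ and $j$ has eigenvalues $t_{j-1}$ and $t_j$. Both this block and $\diag(t,t_j)$ are within $1/2N$ of the scalar $(t_{j-1}+t_j)/2$. Therefore
$$
\|V(t)\Delta V(t)^*-\diag(t,t_1,\dots,t_N)\|\le1/N\qquad(0\le t\le1).
$$
Let $\hat h=\diag(h,t_1,\dots,t_N)$, and define $\hat h'$ in the same way. By functional calculus, the unitary $U=V(h')V(h)^*$ satisfies $\|U\hat hU^*-\hat h'\|\le2/N$. Since $h=h'$ modulo $L$, we also have $U-1\in M_{N+1}(L)$.

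Let $Y$ be the row $(1,y_1,\dots,y_N)$. The first two hypotheses show that $\kappa(Z)=YZY^*$ is a homomorphism from $M_{N+1}(L)$ to $\mathcal M$. The third gives $h\kappa(Z)=\kappa(\hat hZ)$, and hence $\kappa(Z)h=\kappa(Z\hat h)$. Thus $w=1+\kappa(U-1)$ is a unitary with $whw^*-h=\kappa(U\hat hU^*-\hat h)$. Since $h'-h=\kappa(\hat h'-\hat h)$, we conclude that $whw^*-h'=\kappa(U\hat hU^*-\hat h')$.
\end{proof}

\begin{theorem}\label{induced}
Let $J$ be an ideal of a separable $C^*$-algebra $\A$. Suppose there is a $C^*$-subalgebra $\B$ with $\A=\B+J$, such that $K:=\B\cap J$ contains an approximate unit for $J$ and is isomorphic to a finite direct sum of algebras $\mathcal K(\Hi)$. Then
$$
\dn\A=\max\{\dn J,\ \dn\A/J\}.
$$
\end{theorem}

\begin{proof}
Let $n$ be the maximum, which we may assume to be finite. By \eqref{estimate} we need only show that $\dn\A\le n$. An extension of AF algebras is AF \cite{brown}, so we assume $n\ge1$. We may also assume that $\A$ is unital and $1\in\B$.

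An element of $\B_\omega\cap\B'$ that annihilates $K$ also annihilates $J$, so it commutes with $\A=\B+J$. We will use the following two properties of such elements.

\begin{enumerate}
\item[(I)] If $g\in\B_\omega\cap\B'$ is a positive contraction with $gK=0$, and its image in $(\A/J)_\omega$ is factorable for $\A/J$, then $g$ is factorable for $\A$.
\item[(II)] If $c\in K_\omega\cap\B'$ is a positive contraction with $cK=0$, and $z\in K_\omega$, then there is $y\in K_\omega\cap\B'$ with $y^*y=c$ and $zy=0$.
\end{enumerate}

Fix $N\ge1$. By (A), applied four times in $\B$, there are positive contractions $e_0,e_1,e_2,e_3\in K_\omega\cap\B'$ such that $e_0$ acts as a unit on $K$ and $e_{l+1}e_l=e_l$. They commute with $\A$, because each $1-e_l$ annihilates $K$. Put $c=e_3-e_0$, so that
$$
cK=0\qquad\text{and}\qquad c(e_2-e_1)=e_2-e_1 .
$$
Applying (II) successively with $z=e_3+\sum_{l<j}y_ly_l^*$, we obtain $y_1,\dots,y_N\in K_\omega\cap\B'$ such that
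$$
y_j^*y_l=\delta_{j,l}\,c\qquad\text{and}\qquad e_3y_j=0 .
$$
The $y_j$ annihilate $K$, so they commute with $\A$. Let
$$
\rho=\sum_{j=1}^N\big(1-\tfrac jN\big)y_jy_j^* .
$$
This is a positive contraction orthogonal to $e_3$.

Next we bring in the quotient $\A/J=\B/K$. By Lemma \ref{ideal}, the unit of $(\A/J)_\omega$ is a sum of $n+1$ factorable elements. Lift these to positive contractions $k_0,\dots,k_n\in\B_\omega$. Then $1-\sum_ik_i$ and the commutators $[k_i,b]$, $b\in\B$, lie in $K_\omega$. Let $e_4\in K_\omega$ be given by (A) for the algebra generated by $\B$ and all the $e_l$, $y_j$ and $k_i$. The elements $(1-e_4)k_i$ are positive, commute with $\B$, and add up to $1-e_4$. Moreover $e_2+\rho\le e_4$, since $e_2+\rho$ is a positive contraction on which $e_4$ acts as a unit. Define
\begin{align*}
g_0&=(1-e_4)k_0+(e_4-e_2-\rho),\\
g_1&=(1-e_4)k_1+\rho,\\
g_i&=(1-e_4)k_i\qquad(2\le i\le n).
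\end{align*}
These are positive elements of $\B_\omega\cap\B'$ with sum $1-e_2$, so they annihilate $K$. Since $g_i-k_i\in K_\omega$, each $g_i$ is factorable by (I).

For the ideal, apply Lemma \ref{ideal} with $\D=C^*(\A,e_0,\dots,e_3)$ and $u=e_3$. With the resulting $d_0,\dots,d_n$, put
$$
h_i=e_2d_i+g_i\quad(0\le i\le n),\qquad h_0'=e_1d_0+g_0 .
$$
These are positive elements of $\A_\omega\cap\A'$, with $\sum_ih_i=1$ and $h_0'\le h_0$. We have $e_2g_i=0$ for $i\ge1$, and $e_1g_0=0$. By Lemma \ref{sum}, multiplication by each of $h_0',h_1,\dots,h_n$ is a norm limit of factorable maps.

It remains to compare $h_0$ with $h_0'$. The element $c$ commutes with both, and it acts as a unit on $h_0-h_0'=(e_2-e_1)d_0$. Hence it acts as a unit on the ideal $L$ that this difference generates in $C^*(1,h_0,h_0')$. For $x\in L$ we get $xy_j=xcy_j=0$ and $y_j^*y_lx=\delta_{j,l}x$. Using $e_2y_j=0$ and $e_4y_j=y_j$, we also get
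$$
h_0y_jx=y_jx-\rho y_jx=y_jx-\big(1-\tfrac jN\big)y_jcx=\tfrac jN\,y_jx .
$$
Lemma \ref{telescope} now gives a unitary $w\in\A_\omega\cap\A'$ with $\|h_0-w^*h_0'w\|\le2/N$. Therefore
$$
\Big\|a-w^*(h_0'a)w-\sum_{i=1}^nh_ia\Big\|\le\frac2N\|a\|\qquad(a\in\A).
$$
Since $N$ was arbitrary, $\dn\A\le n$. Properties (I) and (II) are established in the two lemmas below, in which we keep the present notation.
\end{proof}

\begin{lemma}
Property {\rm(I)} holds.
\end{lemma}

\begin{proof}
Take maps $\psi_m:\A/J\to F_m$ and order zero maps $F_m\to\A/J$ that factor the image of $g$, and lift the latter to order zero maps $\varphi_m:F_m\to\B$. Then
$$
D(b):=gb-(\varphi_m\psi_m(\dot b))\in K_\omega\qquad(b\in\B),
$$
and $D$ has separable range.

Fix $m$ for the moment. Each summand $\mathcal K(\Hi)$ of $K$ is an ideal of $\B$, so $\B$ acts on $\Hi$. In this representation $\varphi_m$ is the direct sum of a zero map and of maps $x\mapsto x\otimes T$, one for each simple summand of $F_m$, where $T$ is a positive operator. By the Weyl-von Neumann theorem, $T$ is a compact perturbation of a diagonal operator. Hence $K$ has an approximate unit of projections $q_l$ with $\|[q_l,\varphi_m(x)]\|\to0$ for all $x\in F_m$. The compressions of $\varphi_m$ by the $1-q_l$ define an order zero map into
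$$
\textstyle\prod_l(1-q_l)\B(1-q_l)\big/\bigoplus_l(1-q_l)\B(1-q_l),
$$
and this map lifts.

Taking $l$ large enough for each $m$, we obtain projections $P_m\in K$ and order zero maps $\varphi_m':F_m\to(1-P_m)\B(1-P_m)$ such that $\|\varphi_m'-(1-P_m)\varphi_m\|<1/m$, and such that $P=(P_m)$ acts as a unit on the range of $D$. Then $(1-P)gb=(\varphi_m'\psi_m(\dot b))$. On taking adjoints, $gb(1-P)$ is the same element. Thus
$$
gb=PgbP+(\varphi_m'\psi_m(\dot b))\qquad(b\in\B).
$$

Since $\A/J$ is nuclear, the Choi-Effros theorem gives a c.p.c.\ lifting $\sigma:\A/J\to\B$. We have $ga=g\sigma(\dot a)$ for $a\in\A$, because $gJ=0$. Write $g=(g_m)$ with positive contractions $g_m\in\B$. The algebra $P_m\B P_m=P_mKP_m$ is finite-dimensional, and $a\mapsto ga$ is factored through $P_m\B P_m\oplus F_m$ by the c.p.c.\ maps
$$
a\mapsto P_mg_m^{1/2}\sigma(\dot a)g_m^{1/2}P_m\oplus\psi_m(\dot a)
$$
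and the order zero maps $b\oplus x\mapsto b+\varphi_m'(x)$.
\end{proof}

\begin{lemma}
Property {\rm(II)} holds.
\end{lemma}

\begin{proof}
We may work in each summand $\mathcal K(\Hi)$ of $K$ separately and add the results. If $\Hi$ is finite-dimensional, the corresponding component of $c$ is zero, since $cK=0$. Otherwise we replace $\B$ by its image in $B(\Hi)$, which does not affect products with elements of $\mathcal K(\Hi)$. So assume that $K=\mathcal K(\Hi)\subset\B\subset B(\Hi)$. The algebra $\B/K$ is now a quotient of $\A/J$, hence nuclear. By the Choi-Effros theorem there is a unital completely positive map $\tau:\B\to\B$ that vanishes on $K$ and satisfies $\tau(b)-b\in K$.

Represent $c$ by positive contractions $c_m$ of finite rank, with support projections $q_m$, and write $z=(z_m)$ with $z_m\in K$. By the matrix form of Glimm's lemma \cite[\S1.7]{bo}, a unital completely positive map from $\B$ to a matrix algebra that vanishes on $K$ is a point-norm limit of compressions $V^*(\cdot)V$ by isometries into $\Hi$. Thus there are isometries $V_m:q_m\Hi\to\Hi$ with
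$$
\|V_m^*bV_m-q_m\tau(b)q_m\|<1/m
$$
for $b=z_m^*z_m$ and for the first $m$ terms of a fixed dense sequence in $\B$. Put $y=(V_mc_m^{1/2})\in K_\omega$. Since $\tau(z_m^*z_m)=0$, we have $zy=0$. Since $cK=0$, we have
$$
y^*by=c^{1/2}\tau(b)c^{1/2}=cb\qquad(b\in\B).
$$
In particular $y^*y=c$. The four terms of $(by-yb)^*(by-yb)$ are each equal to $cb^*b$, and their signs cancel. Hence $by=yb$.
\end{proof}

\section{The nuclear dimension of $C^*(E)$ and of $\oa$.}\label{themain}

\begin{proposition}\label{finite}
If $E$ is a finite graph, possibly with sinks, then $\dn C^*(E)\le1$.
\end{proposition}

\begin{proof}
We use induction on the number of vertices. Recall that $H\subset E^0$ is {\em hereditary} if $s(e)\in H$ implies $r(e)\in H$. If $E^0$ has no proper nonempty hereditary subset, then $E$ is strongly connected. In that case $C^*(E)$ is $\mathbb C$ if there are no edges, a matrix algebra over $C(\mathbb T)$ if $E$ is a single cycle, and a purely infinite simple Cuntz-Krieger algebra otherwise. The last is a Kirchberg algebra satisfying the UCT, and such algebras have nuclear dimension one by \cite{rss}.

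Suppose now that $H$ is proper, nonempty and hereditary. Write $\A=C^*(E)$, and let $J$ be the ideal generated by $p=\sum_{v\in H}p_v$. It is the closed span of the $s_\mu s_\nu^*$ with $r(\mu)=r(\nu)\in H$. The full corner $p\A p$ of $J$ is generated by a Cuntz-Krieger family for the subgraph induced on $H$. The quotient $\A/J$ is generated by a Cuntz-Krieger family for the subgraph induced on $E^0\setminus H$. By induction, $J$ and $\A/J$ have nuclear dimension at most one.

Let $\B$ be generated by all the $p_v$ and by the $s_e$ with $s(e)\notin H$. The other generators of $\A$ lie in $J$, so $\A=\B+J$. For $v\in H$ let $\Lambda_v$ be the set of paths with range $v$ in which no edge has its source in $H$, the trivial path included. Put $\Lambda=\bigcup_v\Lambda_v$. No path in $\Lambda$ properly extends another, so $s_\mu^*s_\nu=\delta_{\mu,\nu}\,p_{r(\mu)}$ for $\mu,\nu\in\Lambda$. Hence
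$$
K:=\overline{\operatorname{span}}\{s_\mu s_\nu^*:\mu,\nu\in\Lambda\}\cong\bigoplus_{v\in H}\mathcal K(\ell^2(\Lambda_v)).
$$
If $s(e)\notin H$ and $\mu\in\Lambda$, then each of $s_es_\mu$ and $s_e^*s_\mu$ is either zero or $s_\nu$ for some $\nu\in\Lambda$. So $K$ is an ideal of $\B$, and clearly $K\subset J$. Every path with range in $H$ begins with exactly one path in $\Lambda$, so the finite sums of the projections $s_\mu s_\mu^*$, $\mu\in\Lambda$, form an approximate unit for $J$. Multiplying by these sums shows that $\B\cap J=K$. Theorem \ref{induced} now gives $\dn\A\le1$.
\end{proof}

\begin{theorem}\label{main}
Let $\A$ be a $C^*$-algebra generated by a set $\Q$ of commuting projections and by partial isometries $S_i$, $i\in\Gen$, with orthogonal ranges. Suppose that $S_i^*S_i\in\Q$ and $QS_i\in\{0,S_i\}$ for all $i\in\Gen$ and $Q\in\Q$. Then $\dn\A\le1$. In particular,
\begin{enumerate}
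\smallskip
\item[(i)] $\dn C^*(E)\le1$ for every directed graph $E$, and
\smallskip
\item[(ii)] $\dn\oa\le1$ for every $0$-$1$ matrix $A$ with no zero rows.
\end{enumerate}
\end{theorem}

\begin{proof}
Discard the $S_i$ that are zero, and write $P_i=S_iS_i^*$ and $Q_i=S_i^*S_i$. Since nuclear dimension does not increase under directed unions, we may assume that $\Gen$ and $\Q$ are finite. It is enough to treat the unitization $\widetilde\A$.

Each product $QP_i$ is $0$ or $P_i$. So the algebra $R$ generated by $1$, $\Q$ and the $P_i$ is commutative and finite-dimensional, and every $P_i$ is a minimal projection of $R$. (For $\oa$ this is a finite piece of the algebra $\tilde R_A$ of \cite[\S3]{el2}.) Let $E$ be the graph whose vertices are the minimal projections of $R$, with an edge $(i,q)$ from $P_i$ to $q$ whenever $q\le Q_i$. Put
$$
p_q=q\qquad\text{and}\qquad s_{(i,q)}=S_iq .
$$
The $s_{(i,q)}$ are partial isometries with orthogonal ranges, and
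$$
s_{(i,q)}^*s_{(i,q)}=q,\qquad\sum_{q\le Q_i}s_{(i,q)}s_{(i,q)}^*=P_i,\qquad\sum_{q\le Q_i}s_{(i,q)}=S_i .
$$
The vertices other than the $P_i$ are sinks. We therefore have a Cuntz-Krieger family for $E$ that generates $\widetilde\A$, and Proposition \ref{finite} gives $\dn\widetilde\A\le1$.

For (i) let $\Q$ consist of the vertex projections, and for (ii) let it consist of the $S_i^*S_i$.
\end{proof}

The hypotheses also hold for ultragraph algebras, and for the Toeplitz versions of all these algebras, since no summation relation is assumed. For a countable graph, $C^*(E)$ is AF exactly when $E$ has no cycles \cite{dt}. Thus $\dn C^*(E)$ is one if $E$ has a cycle, and zero otherwise.

\section{Two further classes of extensions.}\label{further}

This section is independent of Sections \ref{extensions} and \ref{themain}. It records two more situations in which Lemma \ref{sum} lets the ideal and the quotient share their summands. We will use Lin's theorem \cite{lin}, that almost commuting self-adjoint matrices are near commuting ones, uniformly in their size. It implies that two commuting self-adjoint elements of an ultraproduct of finite-dimensional algebras lift to commuting self-adjoint sequences.

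\begin{lemma}\label{cut}
Let $G$ be an ultraproduct of finite-dimensional $C^*$-algebras, let $\chi:F\to G$ be an order zero map with $F$ finite-dimensional, and let $z\in G$ be a positive contraction commuting with $\chi(F)$. For $0<\delta<1$ there is a projection $r\in G$, commuting with $z$ and $\chi(F)$, such that
$$
rz\ge\delta r,\qquad r\chi(1)\ge\delta r,\qquad(1-r)(z-\delta)_+(\chi(1)-\delta)_+=0 .
$$
\end{lemma}

\begin{proof}
Such a projection satisfies $r\le\delta^{-1}\chi(1)$, so we may treat the simple summands of $F$ separately and add the results. Let $F=M_k$, with matrix units $e_{jl}$. Lift $z$ and $\chi(e_{11})$ to commuting self-adjoint sequences, and let $r_1\in G$ be given by their joint spectral projections for $(\delta,\infty)^2$. Then $r_1$ commutes with $z$ and $\chi(e_{11})$, and it satisfies the three conditions with $\chi(e_{11})$ in place of $\chi(1)$.

The elements $v_j=f_\delta(\chi)(e_{j1})r_1$ commute with $z$ and satisfy
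$$
v_j^*v_l=\delta_{j,l}\,r_1,\qquad\chi(e_{ij})v_l=\delta_{j,l}\,v_i\chi(e_{11}).
$$
So $r=\sum_jv_jv_j^*$ is a projection commuting with $z$, and $\chi(e_{ij})r=v_i\chi(e_{11})v_j^*=r\chi(e_{ij})$. The two inequalities follow from those for $r_1$. The last condition follows from
$$
(z-\delta)_+(\chi(1)-\delta)_+=\sum_jv_j(z-\delta)_+(\chi(e_{11})-\delta)_+v_j^*. \qedhere
$$
\end{proof}

\begin{theorem}\label{two}
Let $J$ be an ideal of a separable $C^*$-algebra $\A$.
\begin{enumerate}
\item[(i)] If $J$ has real rank zero, then $\dn\A=\max\{\dn J,\ \dn\A/J\}$.
\item[(ii)] In general, $\dn\A\le\max\{\dn J,\ \dr\A/J\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $n$ be the relevant maximum. We may assume that $n$ is finite, so that $\A$ is nuclear, and that $\A$ is unital. Fix a finite set $X$ of contractions in $\A$, and $0<\delta<1/2$. By (A), choose a positive contraction $u\in J_\omega\cap\A'$ that acts as a unit on $J$, and put $\D=C^*(\A,u)$. Notice that $\|(1-u)a\|\le\|\dot a\|$ for $a\in\A$.

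Take an approximation of $\A/J$ with $n+1$ summands, lift its order zero maps to $\A$, and multiply them by $1-u$. If the approximation is good enough, we obtain c.p.c.\ maps $\psi_i:\A\to F_i$ and order zero maps $\varphi_i:F_i\to\D$ with $\varphi_i(1)\le1-u$ and
$$
\Big\|(1-u)a-\sum_i\varphi_i\psi_i(a)\Big\|\le\delta\qquad(a\in X).
$$
In case (ii) we can also arrange that
\begin{equation}\label{mult}
\|\varphi_i\psi_i(a)-\varphi_i(1)a\|\le\delta^2,\qquad\|\varphi_i\psi_i(a)-a\varphi_i(1)\|\le\delta^2\qquad(a\in X).
\end{equation}
Indeed, for a sequence of approximations witnessing $\dr\A/J\le n$ we have, in $(\A/J)_\omega$, both $\varphi_i\psi_i(1)\le\varphi_i(1)$ and $\sum_i\varphi_i(1)\le1=\sum_i\varphi_i\psi_i(1)$. So $\varphi_i\psi_i(1)=\varphi_i(1)$ there. By (B), a suitable term of the sequence gives \eqref{mult}.

Apply Lemma \ref{ideal} to $\D$ and $u$, with two refinements. By \cite[Proposition 3.2]{wz}, the maps $\psi_{i,m}$ in an approximation of $J$ can be chosen asymptotically of order zero. We can therefore make the induced maps have order zero on the separable algebra $C^*(u\D)$, and then each $\Psi_i$ has order zero. In case (i) we proceed differently. An order zero map $\varphi$ from $M_k$ into $J$ is a norm limit of c.p.c.\ maps into finite-dimensional subalgebras, as one sees by approximating $\varphi(e_{11})$ by elements with finite spectrum in the hereditary subalgebra it generates. So we can take the $\varphi_{i,m}$ to be inclusions. Then $\Phi_i$ is an injective homomorphism, and $\Psi_i$ again has order zero by \eqref{PhiPsi}.

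We now drop the index $i$. By Lemma \ref{sum}, it suffices to show that
$$
\theta(a)=da+\varphi\psi(a)
$$
is within $5\delta$, on $X$, of a sum of two factorable maps with orthogonal values at $1$. Two kinds of maps are factorable: $\Phi$ composed with any c.p.c.\ map $\A\to G$, by the Choi-Effros theorem, and any order zero map $F\to\A_\omega$ composed with $\psi$, by projectivity.

Put $y=\varphi(1)$, $z=\Psi(1)$, $\pi=\pi_\Psi$ and $\varphi'=(\varphi-\delta)_+$. Then $d=\Phi(z)$ and $d+y\le1$. If $g=g_0z=zg_0$ with $g_0\in G$, then multiplying \eqref{PhiPsi} by $\pi_\Phi(g_0)$ gives
\begin{equation}\label{module}
\Phi(g\pi(x))=\Phi(g)x,\qquad\Phi(\pi(x)g)=x\Phi(g)\qquad(x\in\D).
\end{equation}
Let $r$ be given by Lemma \ref{cut} for $z$ and $\chi=f_\delta(\Psi)\circ\varphi$. Since $rf_\delta(z)=r$, the projection $r$ commutes with $\pi(\varphi(F))$, and
\begin{equation}\label{rprops}
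r\,\pi(f_\delta(y))=r,\qquad(1-r)(z-\delta)_+\,\pi((y-\delta)_+)=0 .
\end{equation}

{\em Case} (i). Taking spectral projections of a lift of $(1-r)z$, we find a projection $r'\le1-r$ that commutes with $z$ and satisfies $r'z\ge2\delta r'$ and $\|(1-r-r')z\|\le2\delta$. By \eqref{rprops}, $r'$ annihilates $\pi(\varphi'(F))$. Hence, by \eqref{module}, the projection $P=\Phi(r+r')$ commutes with $\varphi'(F)$, and $P\D P\subset\Phi(G)$. Also, $P$ commutes with $d$, and $\|(1-P)d\|\le2\delta$. Thus $\theta(a)$ is within $5\delta$ of
$$
P\big(da+\varphi'\psi(a)\big)P+(1-P)\varphi'\psi(a).
$$
The first term is a c.p.c.\ map into $\Phi(G)\cong G$, and $(1-P)\varphi'$ has order zero. So both terms are factorable, and they are orthogonal.

{\em Case} (ii). Put $z'=(z-\delta)_+$, $d'=\Phi(rz')$ and $d''=\Phi((1-r)z')$. Then $d'd''=0$ and $\|d-d'-d''\|\le\delta$. By \eqref{module} and \eqref{rprops}, $d'$ commutes with $\varphi(F)$, $d'f_\delta(y)=d'$, and $d''(y-\delta)_+=0$. It follows that
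$$
d'f_\delta(\varphi)+\varphi'=\big(d'+(y-\delta)_+\big)f_\delta(\varphi)
$$
is an order zero map whose value at $1$ is orthogonal to $d''$. Hence
$$
\theta'(a)=d'f_\delta(\varphi)(\psi(a))+\varphi'\psi(a),\qquad\theta''(a)=\Phi\big((1-r)z'\pi(a)(1-r)\big)
$$
are factorable maps with orthogonal values at $1$.

Let $a\in X$. Since $f_\delta(t)/t\le1/\delta$, \eqref{mult} shows that $b=f_\delta(\varphi)(\psi(a))$ is within $\delta$ of both $f_\delta(y)a$ and $af_\delta(y)$. The first estimate gives $\|d'a-d'b\|\le\delta$. The second gives $\|\pi(a)r-\pi(b)r\|\le\delta$, and $\pi(b)$ commutes with $r$. So
$$
\|d''a-\theta''(a)\|=\big\|\Phi\big((1-r)z'\pi(a)r\big)\big\|\le\delta .
$$
Altogether $\|\theta(a)-\theta'(a)-\theta''(a)\|\le4\delta$.
\end{proof}

Every type I algebra has a composition series $(J_\beta)$ whose subquotients $J_{\beta+1}/J_\beta$ have continuous trace. For a separable continuous trace algebra, the nuclear dimension and the decomposition rank both equal the covering dimension of the spectrum \cite[\S2]{wz}.

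\begin{corollary}\label{typeone}
The nuclear dimension of a separable type I $C^*$-algebra is the supremum of the covering dimensions of the spectra of the $J_{\beta+1}/J_\beta$, for any such composition series.
\end{corollary}

\begin{proof}
The supremum is a lower bound by \eqref{estimate}. It bounds $\dn J_\beta$ for all $\beta$ by transfinite induction, using Theorem \ref{two}(ii) at successor ordinals and directed unions at limit ordinals.
\end{proof}

\section{Examples with circles in the spectrum}

In the following examples Condition (K) fails, so the bound of \cite{fs} does not apply.

\begin{example}
Let $E$ have vertices $1,\dots,k$, with one edge from $i$ to $j$ whenever $i\le j$. By \cite{hs}, $C^*(E)$ is the algebra of the quantum sphere $S_q^{2k-1}$, $0<q<1$. It has a composition series with $k$ subquotients, each Morita equivalent to $C(\mathbb T)$, so \eqref{estimate} gives the bound $2k-1$. By Theorem \ref{main} the nuclear dimension is one for every $k$. For $k=2$ this says that $\dn C(SU_q(2))=1$.
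\end{example}

\begin{example}
Let $E$ have two loops at a vertex $v$, one loop at a vertex $w$, and an edge from $v$ to $w$. There is an exact sequence
$$
0\to C(\mathbb T)\otimes\mathcal K\to C^*(E)\to\mathcal O_2\to0 .
$$
The ideal does not have real rank zero, and the quotient has infinite decomposition rank, so Theorem \ref{two} gives no information about this extension. It is for extensions of this kind that we need Lemma \ref{telescope}. Joining infinitely many copies of $E$ in a chain produces a graph algebra in which the two kinds of subquotients alternate infinitely often, and its n uclear dimension is still one.
\end{example}

\begin{remark}
We have not shown that the lower estimate in \eqref{estimate} is exact for every extension. The proof of Theorem \ref{induced} uses the compact operators twice: to find the copies $y_j$, and to see that inserting them preserves factorability. We do not know what should replace these steps for a general ideal.
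\end{remark}

\end{document}
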